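\documentclass{amsart}

\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Uniform estimates on Cartan domains]{Failure of uniform estimates for
$\dbar$ on Cartan domains of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every irreducible bounded symmetric domain of rank at least two
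carries a $\dbar$-closed $(0,1)$-form $f$, continuous on the closure, for which
$\dbar u=f$ has no bounded solution. This answers a question of Henkin and
Leiterer and proves a conjecture of Sergeev. The construction also rules out
bounded holomorphic extension from smooth quadrics in the three-dimensional Lie
ball.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setup and Background}

A bounded domain $\Omega\subset\CC^n$ is said to admit \textit{uniform
estimates} if there is a constant $C$ such that, for every bounded
$\dbar$-closed $(0,1)$-form $f$ on $\Omega$, the equation
\begin{equation}
\label{dbar}
\dbar u=f
\end{equation}
has a solution with $\norm{u}_{L^\infty(\Omega)}\le
C\norm{f}_{L^\infty(\Omega)}$.

Uniform estimates hold on smooth strongly pseudoconvex domains
\cite{GL,Hen70} and on smooth convex domains of finite type \cite{DFF}.
Sergeev and Henkin \cite{SH} proved them for a class of pseudoconvex polyhedra
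that contains the products of balls. Pseudoconvexity is not enough. Smooth
counterexamples were built by Sibony \cite{Sib} and Berndtsson \cite{Ber}, and a
recent preprint of Du \cite{Du} gives counterexamples of finite type.

Balls and polydiscs are the simplest bounded symmetric domains. We always take
such a domain in its standard (Harish-Chandra) realization, which is circular
and convex. It is a product of irreducible factors, the \textit{Cartan domains}.
Those of rank one are the balls. Those of higher rank include the unit balls of
the spaces of $p\times q$ matrices, $p,q\ge2$, and the \textit{Lie balls}
\[
\mathbb{L}_n=\Big\{z\in\CC^n\,:\,\abs{z}^2+\sqrt{\abs{z}^4-\abs{z\cdot z}^2}<1\Big\},
\qquad n\ge3,
\]
where $z\cdot z=z_1^2+\dots+z_n^2$.

Henkin and Leiterer \cite{HL} asked whether the classical Cartan domains of rank
at least two admit uniform estimates, and Sergeev conjectured that the Lie balls
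do not. Both problems are recorded by Dong, Li and Treuer in \cite{DLT}, the
closest earlier work that we know. That paper gives sharp pointwise bounds for
the canonical solution when $f$ is bounded in the Bergman metric, and uniform
bounds under additional conditions on $f$. It leaves open the case of forms with
bounded coefficients, and we are not aware of a later answer for any Cartan
domain of higher rank.

\subsection{Results}

We settle the question for all Cartan domains, including the two exceptional
ones.

\begin{theorem}
\label{main}
Let $\Omega\subset\CC^n$ be a bounded symmetric domain with an irreducible
factor of rank at least two. Then $\Omega$ does not admit uniform estimates.
More precisely:
\begin{enumerate}
\item For every $N$ there is a $\dbar$-closed $(0,1)$-form $f$, smooth on
$\CC^n$, such that $\norm{f}_{L^\infty(\Omega)}\le1$ and every solution of
\eqref{dbar} on $\Omega$ has $\norm{u}_{L^\infty(\Omega)}\ge N$.
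\item There is a $\dbar$-closed $(0,1)$-form $f$ with coefficients in
$C(\overline\Omega)$ for which \eqref{dbar} has no solution in
$L^\infty(\Omega)$.
\end{enumerate}
\end{theorem}

Together with the positive result of \cite{SH}, this gives a classification.

\begin{corollary}
\label{class}
A bounded symmetric domain admits uniform estimates if and only if it is a
product of balls.
\end{corollary}

The obstruction behind Theorem \ref{main} also prevents bounded extension.

\begin{theorem}
\label{ext}
Let $0<\abs{v}<1$ and $V_v=\{z\in\CC^3\,:\,z\cdot z=v\}$. There is a function,
continuous on $V_v\cap\overline{\mathbb{L}}_3$ and holomorphic on
$V_v\cap\mathbb{L}_3$, that has no bounded holomorphic extension to
$\mathbb{L}_3$.
\end{theorem}

\begin{remark}
The quadric $V_v$ is smooth, and it meets $\partial\mathbb{L}_3$ transversally,
at real-analytic boundary points only (Remark \ref{transversal}). In a strongly
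pseudoconvex domain, these conditions guarantee a bounded extension
\cite{Hen72}. For failures of extension on other domains, see \cite{DM}.
\end{remark}

\subsection{Organization and Outline}

Our argument resembles the scheme that L. Chen \cite{Chen} used for the Bergman projection on
the Hartogs triangle, which draws on \cite{CS} and \cite{Str}. One passes to a
product model, rewrites derivatives in a disc variable as powers of a tangential
operator, and integrates by parts. In \cite{Chen} this yields an estimate. Here
it yields measures that annihilate holomorphic functions.

In section \ref{sec2}, we reduce to $\mathbb{L}_3$ and parametrize its boundary
by the product of a $3$-sphere and the disc of the variable $v=z\cdot z$. In
section \ref{sec3}, each derivative in $v$ is exchanged for two tangential
derivatives on the sphere. In section \ref{sec4}, we use this to construct a
measure on the sphere. Its pairing with any holomorphic polynomial vanishes to a
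prescribed order at $v=0$, and yet it has full norm as a functional on every
fiber $V_v$ with $0<\abs{v}<1$. In section \ref{sec5}, the theorems follow from
Stokes' formula and the Schwarz lemma in the variable $v$.

Section \ref{sec4} borrows three ideas from function theory in the ball. These
are the Ryll--Wojtaszczyk polynomials \cite{RW}, built from peak functions as in
\cite{Rud86}; Riesz products on the sphere, see \cite{Dou}; and the argument
behind Henkin's theorem on what are now called Henkin measures, see
\cite[Chapter 9]{Rud80}. We prove the versions that we need.

\section{Pass to a Product Model of the Boundary}
\label{sec2}

\subsection{Reduce to Symmetric $2\times2$ Matrices}

Let $\mathrm{Sym}_2$ be the space of complex symmetric $2\times2$ matrices with
the operator norm, and let $\cD$ be its open unit ball. The linear map
\[
z\mapsto Z=\begin{pmatrix}z_1+iz_2&iz_3\\ iz_3&z_1-iz_2\end{pmatrix}
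\]
satisfies $\det Z=z\cdot z$ and $\operatorname{tr}Z^*Z=2\abs{z}^2$. It therefore
identifies $\mathbb{L}_3$ with $\cD$, and $V_v$ with $\{\det Z=v\}$.

\begin{lemma}
\label{retract}
For $\Omega$ as in Theorem \ref{main}, there are linear maps
$\iota:\mathrm{Sym}_2\to\CC^n$ and $\pi:\CC^n\to\mathrm{Sym}_2$ with
$\pi\circ\iota=\mathrm{id}$, $\iota(\cD)\subset\Omega$, and
$\pi(\Omega)\subset\cD$.
\end{lemma}

\begin{proof}
After projecting onto a factor, we may assume that $\Omega$ is irreducible. We
use the following standard facts, see \cite{Loos}. A tripotent of rank two in
the Jordan triple of $\Omega$ gives a Peirce decomposition
$\CC^n=E_2\oplus E_1\oplus E_0$, with projections $\pi_2,\pi_1,\pi_0$. The maps
$t^2\pi_2+t\pi_1+\pi_0$, $\abs{t}=1$, preserve $\Omega$. The section
$\Omega\cap E_2$ is irreducible, of tube type and of rank two, so it is linearly
equivalent to $\mathbb{L}_k$ for some $k\ge3$.

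Multiply these maps by $t^{-2}$ and average over $t$. Since $\Omega$ is circular
and convex, we get $\pi_2(\Omega)\subset\Omega\cap E_2$. Next, $\mathbb{L}_k$ is
convex and invariant under $(z',z'')\mapsto(z',-z'')$, where $z'\in\CC^3$. Hence
$(z',z'')\mapsto z'$ maps it onto its section $\mathbb{L}_3$. The composition of
the two projections is $\pi$, and $\iota$ is the inclusion.
\end{proof}

For $p\times q$ matrices, for example, one can take $\pi$ to be the symmetric
part of the upper left $2\times2$ block.

\subsection{Parametrize $\partial\cD$ by $S\times\overline{\mathbb{D}}$}

Let $\mathbb{D}$ be the unit disc and $\mathbb{D}^*=\mathbb{D}\setminus\{0\}$.
Let $S$ be the unit sphere of $\CC^2$, with its rotation-invariant probability
measure $\sigma$. For a column vector $s\in S$, put
$\tilde s=(-\overline{s}_2,\overline{s}_1)^T$. The matrix with columns $s$ and
$\tilde s$ belongs to $SU(2)$.

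\begin{definition}
For $s\in S$ and $v\in\overline{\mathbb{D}}$, we set
\[
\Psi(s,v)=ss^T+v\,\tilde s\tilde s^T.
\]
We write $\mathcal{P}$ for the holomorphic polynomials on $\mathrm{Sym}_2$, and
\[
\norm{F}_v=\max_{s\in S}\abs{F(\Psi(s,v))},\qquad F\in\mathcal{P}.
\]
\end{definition}

\begin{lemma}
\label{fiber}
For $\abs{v}\le1$ we have $\Psi(S,v)=\{Z\in\partial\cD\,:\,\det Z=v\}$. If
$v\in\mathbb{D}^*$ and $F\in\mathcal{P}$, then $\norm{F}_v$ is the maximum of
$\abs{F}$ on $V_v\cap\overline{\cD}$.
\end{lemma}

\begin{proof}
We have $\Psi(s,v)=U\operatorname{diag}(1,v)U^T$ with $U=(s,\tilde s)\in SU(2)$,
so $\Psi(s,v)$ has norm $1$ and determinant $v$. Conversely, the Takagi
factorization writes any $Z\in\partial\cD$ as $U\operatorname{diag}(1,t)U^T$
with $0\le t\le1$ and $U$ unitary. Then $U=(s,e^{i\theta}\tilde s)$ for some $s$
and $\theta$, and $Z=\Psi(s,te^{2i\theta})$. The last assertion is the maximum
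principle on the complex surface $V_v$.
\end{proof}

\begin{remark}
\label{transversal}
At a point of $\partial\cD$ with $\abs{\det Z}<1$, the largest singular value is
simple, so $\partial\cD$ is a real-analytic hypersurface there. Since
$\det\Psi(s,v)=v$, the restriction of $\det$ to this hypersurface is a
submersion. Thus $V_v$ is transversal to it.
\end{remark}

\section{Exchange the Disc Variable for a Tangential Operator}
\label{sec3}

\subsection{The Tangential Operator}

By a \textit{polynomial on $S$} we mean a polynomial in $s$ and $\overline s$.
The monomial $s^\alpha\overline s^\beta$ has \textit{frequency}
$\abs{\alpha}-\abs{\beta}$, and its integral over $S$ is zero unless the
frequency is zero. The frequencies of a polynomial are those of its monomials. A
function or measure on $S$ is \textit{even} if it is invariant under
$s\mapsto-s$. Note that $\Psi(\cdot,v)$ is even.

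\begin{definition}
We use the vector fields
\[
L=-\overline s_2\frac{\partial}{\partial s_1}
+\overline s_1\frac{\partial}{\partial s_2},
\qquad
\overline L=-s_2\frac{\partial}{\partial\overline s_1}
+s_1\frac{\partial}{\partial\overline s_2}.
\]
For $a\in S$, we put
\[
x_a(s)=\overline a^Ts,\qquad y_a(s)=\overline a^T\tilde s,\qquad
q_a(Z)=\overline a^TZ\overline a.
\]
We let $\mathcal{P}_0\subset\mathcal{P}$ be the span of the powers $q_a^l$ with
$a\in S$ and $l\ge1$.
\end{definition}

The real and imaginary parts of $L$ are linear vector fields that annihilate
$\abs{s}^2$. They generate rotations, so
\begin{equation}
\label{parts}
\int_S\varphi\,\overline L\psi\,d\sigma=-\int_S\psi\,\overline L\varphi\,d\sigma
\end{equation}
for smooth $\varphi$ and $\psi$. The operator $L$ lowers frequencies by $2$, and
$\overline L$ lowers the degree in $\overline s$ by $1$. We also have
$\abs{x_a}^2+\abs{y_a}^2=1$ on $S$, and
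\begin{equation}
\label{xy}
Lx_a=y_a,\qquad Ly_a=0,\qquad\overline Lx_a=0,\qquad\overline Ly_a=-x_a.
\end{equation}

The next lemma shows that, on the powers $q_a^l$, taking $k$ derivatives in $v$
at $v=0$ amounts to applying $L^{2k}$.

\begin{lemma}
\label{convert}
For $a\in S$ and $l\ge1$,
\begin{equation}
\label{expand}
q_a^l\circ\Psi=\sum_{k=0}^l\binom lk v^kx_a^{2l-2k}y_a^{2k}
=\sum_{k=0}^l\binom lk\frac{(2l-2k)!}{(2l)!}\,v^kL^{2k}\big(x_a^{2l}\big).
\end{equation}
The $k$th term is a spherical harmonic of degree $2l$ and frequency $2l-4k$.
\end{lemma}

\begin{proof}
Expand $q_a\circ\Psi=x_a^2+vy_a^2$ to the power $l$ and use \eqref{xy}. The
linear function $x_a$ is holomorphic, $y_a$ is anti-holomorphic, and
\[
\sum_{j=1}^2\frac{\partial x_a}{\partial s_j}
\frac{\partial y_a}{\partial\overline s_j}
=\overline a_1\overline a_2-\overline a_2\overline a_1=0.
\]
Hence every product $x_a^iy_a^j$ is harmonic on $\CC^2$. It has degree $i+j$ and
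frequency $i-j$.
\end{proof}

\subsection{Integrate by Parts}

From now on, $M$ is a positive integer. We need one lemma that produces
vanishing at $v=0$, and one that computes the first term that survives.

\begin{lemma}
\label{vanish}
Let $W$ be a polynomial on $S$ all of whose frequencies exceed $6M$. For every
$F\in\mathcal{P}$, the polynomial
\[
v\mapsto\int_SF(\Psi(s,v))\,\re\big(L^{2M}W\big)\,d\sigma(s)
\]
is divisible by $v^M$.
\end{lemma}

\begin{proof}
Write $F\circ\Psi=\sum_kU_k(s)v^k$, and fix $k<M$. By the definition of $\Psi$,
the polynomial $U_k$ is homogeneous of degree $2k$ in $\overline s$. Its
frequencies are therefore at least $-2k$, while those of $L^{2M}W$ exceed $2M$.
So $\int U_kL^{2M}W\,d\sigma=0$. Moreover $\overline L^{2M}U_k=0$, and
\eqref{parts} gives
\[
\int_SU_k\,\overline{L^{2M}W}\,d\sigma
=\int_S\big(\overline L^{2M}U_k\big)\overline W\,d\sigma=0.\qedhere
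\]
\end{proof}

\begin{lemma}
\label{pairing}
Let $m>M$, let $P$ be a linear combination of the functions $x_a^{2m}$, and let
$F\in\mathcal{P}_0$. Then
\begin{align}
\int_SF(\Psi(s,v))\,d\sigma&=0,\label{pair0}\\
\int_SF(\Psi(s,v))\,\overline{L^{2M}P}\,d\sigma
&=(2M)!\binom mMv^M\int_SF(\Psi(s,0))\,\overline P\,d\sigma,\label{pair1}\\
\int_SF(\Psi(s,v))\,L^{2M}P\,d\sigma&=c\,v^{m-M},\label{pair2}
\end{align}
where $c$ does not depend on $v$.
\end{lemma}

\begin{proof}
By linearity, take $F=q_a^l$. Spherical harmonics of different degrees are
orthogonal. This proves \eqref{pair0}. Since $P$ and $L^{2M}P$ are spherical
harmonics of degree $2m$, it also shows that all integrals in \eqref{pair1} and
\eqref{pair2} vanish when $l\ne m$.

Let $l=m$. The frequency of $L^{2M}P$ is $2m-4M$. So only the term $k=m-M$ of
\eqref{expand} contributes to \eqref{pair2}, and only the term $k=M$ contributes
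to \eqref{pair1}. For the latter, apply \eqref{parts} $2M$ times and use
$\overline L^{2M}(x_a^{2m-2M}y_a^{2M})=(2M)!\,x_a^{2m}$.
\end{proof}

\section{Construct the Test Measure}
\label{sec4}

\subsection{Sums of Peak Functions}

For $s,a\in S$, let
\[
d(s,a)=\abs{y_a(s)}=\sqrt{1-\abs{x_a(s)}^2}=\norm{ss^*-aa^*}.
\]
This is a metric on $S$ modulo the circle action $s\mapsto e^{i\theta}s$. A cap
$\{s:d(s,a)<t\}$ has measure $t^2$ when $t\le1$. Since
$q_a\circ\Psi=x_a^2+vy_a^2$, we have
\begin{equation}
\label{peak}
\abs{q_a(\Psi(s,v))}\le1-(1-\abs{v})\,d(s,a)^2\le e^{-(1-\abs{v})d(s,a)^2}.
\end{equation}

Let $K\ge2$ be an integer. For $m>K^2$, choose a maximal set $A_m\subset S$
whose points have mutual distances at least $K/\sqrt m$. Comparing measures of
caps, we see that at most $(2t+1)^2$ points of $A_m$ lie within distance
$t/\sqrt m$ of any given point. Hence, with $t_a=\sqrt m\,d(s,a)$,
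\begin{equation}
\label{count}
\sum_{a\in A_m,\ t_a\ge j}t_a^ke^{-\varepsilon t_a^2}
\le\sum_{l\ge j}(2l+3)^2(l+1)^ke^{-\varepsilon l^2}<\infty
\end{equation}
for $\varepsilon>0$ and integers $j,k\ge0$. The right-hand side is independent
of $s$, $m$, and $K$. We fix $K$ so large that it is at most $1/8$ when $j=K-1$,
$k=0$, and $\varepsilon=1$.

\begin{definition}
For $m>K^2$, we set
\[
H_m(s,v)=\sum_{a\in A_m}q_a(\Psi(s,v))^m,\qquad
P_m(s)=H_m(s,0)=\sum_{a\in A_m}x_a(s)^{2m}.
\]
\end{definition}

\begin{lemma}
\label{sums}
Let $0<\rho<1$.
\begin{enumerate}
\item We have $\abs{H_m(s,v)}\le C_\rho$ for $\abs{v}\le\rho$, and
$\abs{L^kP_m}\le B_km^{k/2}$ on $S$ for $m\ge k$. The constants are independent
of $m$.
\item There is $c_0>0$ such that every continuous $G\ge0$ on $S$ satisfies
\[
\liminf_{m\to\infty}\int_SG\abs{P_m}^2d\sigma\ge c_0\int_SG\,d\sigma.
\]
\item For every even polynomial $G$ on $S$ there are $F_m\in\mathcal{P}_0$,
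independent of $\rho$, such that
\[
\sup_{s\in S,\ \abs{v}\le\rho}\abs{G(s)H_m(s,v)-F_m(\Psi(s,v))}=O(m^{-1/2}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first bound follows from \eqref{peak} and \eqref{count}. For the second,
\eqref{xy} gives
\[
\abs{L^kx_a^{2m}}\le(2m)^k\abs{y_a}^k\abs{x_a}^{2m-k}
\le2^km^{k/2}\,t_a^ke^{-t_a^2/2},
\]
and we sum over $a$ using \eqref{count}.

(2) Suppose that $a\in A_m$ and $d(s,a)<1/\sqrt m$. Then
$\abs{x_a(s)}^{2m}\ge(1-1/m)^m\ge1/4$. By the choice of $K$, the other terms of
$P_m(s)$ have total size at most $1/8$. Thus $\abs{P_m}\ge1/8$ on these caps,
which are disjoint and have measure $1/m$ each. The concentric caps of radius
$K/\sqrt m$ cover $S$, by the maximality of $A_m$.

Since $\abs{P_m}$ is invariant under the circle action, we may replace $G$ by
its circular average. Uniform continuity and $\#A_m\le m$ then give
\[
\int_SG\abs{P_m}^2d\sigma\ge\frac1{64m}\sum_{a\in A_m}G(a)-o(1),\qquad
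\int_SG\,d\sigma\le\frac{K^2}m\sum_{a\in A_m}G(a)+o(1).
\]
So we can take $c_0=1/(64K^2)$.

(3) It suffices to treat a monomial $G$ of even frequency $2k$. For
$m>2\abs{k}$, put
\[
F_m=\sum_{a\in A_m}G(a)\,q_a^{m+k}.
\]
Fix $s$, $v$, and $a$. Write $d=d(s,a)$, $q=q_a(\Psi(s,v))$, and
$x_a(s)=e^{i\theta}\abs{x_a(s)}$. Then
$\abs{s-e^{i\theta}a}^2=2-2\abs{x_a(s)}\le2d^2$, so that
\[
G(s)=e^{2ik\theta}G(a)+O(d),\qquad q=e^{2i\theta}+O(d^2),\qquad\abs{q}\le1.
\]
Therefore $G(s)-G(a)q^k=O(d)$ if $k\ge0$, and $G(s)q^{\abs{k}}-G(a)=O(d)$ if
$k<0$, with constants depending only on $G$. In either case \eqref{peak} yields
\[
\abs{G(s)q^m-G(a)q^{m+k}}\le C_G\,d\abs{q}^{m-\abs{k}}
\le C_G\,m^{-1/2}\,t_ae^{-(1-\rho)t_a^2/2}.
\]
Summing over $a$ with \eqref{count} proves the claim.
\end{proof}

\subsection{A Corrected Riesz Product}

Fix $\kappa>0$ with $\kappa B_{2M}\le1/2$. For $m\ge2M$, the function
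\[
\psi_m=\kappa m^{-M}L^{2M}P_m
\]
satisfies $\abs{\psi_m}\le1/2$ on $S$. An ordinary Riesz product would pass from
a density $R$ to $R(1+\re\psi_m)$. We place $R$ under the tangential operator
instead, so that Lemma \ref{vanish} applies with no error term.

\begin{lemma}
\label{step}
Let $R$ be a real, even polynomial that is positive on $S$, and put
\[
R^{(m)}=R+\kappa m^{-M}\re L^{2M}(RP_m).
\]
Then $R^{(m)}$ is even, and it is positive on $S$ for large $m$. Moreover, there
is $\gamma>0$, depending only on $M$, such that
\[
\liminf_{m\to\infty}\ \min_{v\in E}\,
\re\Big(v^{-M}\int_Sg\,H_m(\cdot,v)\,R^{(m)}\,d\sigma\Big)
\ge\gamma\int_SgR\,d\sigma
\]
for every compact $E\subset\mathbb{D}^*$ and every even polynomial $g\ge0$ on
$S$.
\end{lemma}

\begin{proof}
The operator $L$ preserves evenness. By the Leibniz rule and Lemma
\ref{sums}(1),
\begin{equation}
\label{leibniz}
R^{(m)}=R\big(1+\tfrac12\psi_m+\tfrac12\overline\psi_m\big)+O(m^{-1/2})
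\end{equation}
uniformly on $S$. This gives positivity for large $m$.

Let $G=gR$, and take $F_m$ from Lemma \ref{sums}(3). All error terms below are
uniform for $v\in E$. First, \eqref{pair0} gives $\int GH_m\,d\sigma=o(1)$.

Next, choose $\rho<1$ with $E\subset\{\abs{v}<\rho\}$. The integrals
$\int(F_m\circ\Psi)\psi_m\,d\sigma$ are bounded on $\abs{v}=\rho$, uniformly in
$m$. By \eqref{pair2} they are multiples of $v^{m-M}$, so they tend to zero on
$E$. Hence $\int GH_m\psi_m\,d\sigma=o(1)$.

Finally, we use \eqref{pair1} and apply Lemma \ref{sums}(3) both at $v$ and at
$0$. This gives
\[
\int_SGH_m\overline\psi_m\,d\sigma
=\kappa\,(2M)!\,m^{-M}\binom mMv^M\int_SG\abs{P_m}^2d\sigma+o(1).
\]
Combine these three estimates with \eqref{leibniz} and Lemma \ref{sums}(2). The
assertion follows with $\gamma=\kappa c_0(2M)!/(2\cdot M!)$.
\end{proof}

Iterating this step produces the measure on which both theorems rest.

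\begin{proposition}
\label{measure}
For every $M\ge1$ there is a probability measure $\mu$ on $S$ such that the
functionals
\begin{equation}
\label{ell}
\ell_v(u)=\int_Su(\Psi(s,v))\,d(\mu-\sigma)(s),\qquad
u\in C(\overline{\cD}),\quad\abs{v}\le1,
\end{equation}
have the following two properties.
\begin{enumerate}
\item For each $F\in\mathcal{P}$, the polynomial $v\mapsto\ell_v(F)$ is
divisible by $v^M$.
\item For each $v\in\mathbb{D}^*$,
\[
\sup\big\{\abs{\ell_v(F)}\,:\,F\in\mathcal{P},\ \norm{F}_v\le1\big\}=2.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Construction of $\mu$.} Choose even polynomials $g_1,g_2,\dots\ge0$ that
are uniformly dense among the nonnegative even continuous functions on $S$.
Choose increasing nonempty compact sets $E_j$ with union $\mathbb{D}^*$.

Start with $R_0=1$ and $m_0=0$. Given $R_{j-1}$ and $m_{j-1}$, let
\[
d_j=j+2m_{j-1}+\max_{i\le j}\deg g_i.
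\]
By Lemma \ref{step}, we can take $m_j>m_{j-1}$ so large that
$R_j=R_{j-1}^{(m_j)}$ is positive, all frequencies of $R_{j-1}P_{m_j}$ exceed
$6M+d_j$, and
\begin{equation}
\label{choice}
\re\Big(v^{-M}\int_Sg_i\,H_{m_j}(\cdot,v)\,R_j\,d\sigma\Big)
\ge\gamma\int_Sg_iR_{j-1}\,d\sigma-\frac1j
\end{equation}
for all $i\le j$ and $v\in E_j$.

The frequencies of $R_j-R_{j-1}$ exceed $d_j$ in absolute value, and $d_j$
increases to infinity. Hence the $R_j\sigma$ are probability measures, and they
converge weak* to an even probability measure $\mu$ with
\begin{equation}
\label{moments}
\int_SG\,d\mu=\int_SGR_{j-1}\,d\sigma\qquad\text{whenever }\deg G\le d_j.
\end{equation}

\textit{Proof of (1).} By \eqref{moments}, $\ell_v(F)$ is a finite sum of the
integrals $\int(F\circ\Psi)(R_j-R_{j-1})\,d\sigma$. Each of them is divisible by
$v^M$, by Lemma \ref{vanish} with $W=R_{j-1}P_{m_j}$.

\textit{Proof of (2).} Fix $v\in\mathbb{D}^*$, and denote the supremum by $N_v$.
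Clearly $N_v\le2$. The Hahn--Banach theorem gives a complex measure $\tau$ on
$S$ with $\norm{\tau}\le N_v$ and
\[
\int_SF(\Psi(s,v))\,d\tau=\ell_v(F),\qquad F\in\mathcal{P}.
\]
After symmetrizing, we may assume that $\tau$ is even. Put $\nu=\mu-\tau$, so
that
\begin{equation}
\label{nu}
\int_SF(\Psi(s,v))\,d\nu=\int_SF(\Psi(s,v))\,d\sigma,\qquad F\in\mathcal{P}.
\end{equation}
In particular $\nu(S)=1$. We show that $\nu$ and $\mu$ are mutually singular.

The functions $H_{m_j}(\cdot,v)$ are even and uniformly bounded. A subsequence
therefore converges weakly in $L^2(\mu+\abs{\nu})$ to an even function $H$. Let
$G$ be an even polynomial. Lemma \ref{sums}(3), \eqref{nu}, and \eqref{pair0}
show that $\int GH_m(\cdot,v)\,d\nu\to0$, so $\int GH\,d\nu=0$. The measure
$H\nu$ is even, so it also annihilates the odd polynomials. Thus
\begin{equation}
\label{Hnu}
H=0\qquad\abs{\nu}\text{-almost everywhere}.
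\end{equation}

For $i\le j$, we have $\deg g_i\le d_j$ and
$\deg(g_iH_{m_j}(\cdot,v))\le d_{j+1}$. By \eqref{moments}, we may replace both
$R_j\,d\sigma$ and $R_{j-1}\,d\sigma$ in \eqref{choice} by $d\mu$. Passing to
the limit along the subsequence, we obtain
\[
\int_Sg_i\big(\re(v^{-M}H)-\gamma\big)\,d\mu\ge0\qquad\text{for all }i.
\]
By the density of the $g_i$ and the evenness of $H$ and $\mu$,
\begin{equation}
\label{Hmu}
\re(v^{-M}H)\ge\gamma>0\qquad\mu\text{-almost everywhere}.
\end{equation}

By \eqref{Hnu} and \eqref{Hmu}, the measures $\mu$ and $\nu$ are mutually
singular. Hence $N_v\ge\norm{\mu-\nu}=\norm{\mu}+\norm{\nu}\ge2$.
\end{proof}

\section{Proof of the Main Theorems}
\label{sec5}

\subsection{Smooth Data on $\cD$}

We first prove Theorem \ref{main}(1) in the model domain.

\begin{lemma}
\label{smooth}
There are constants $c,C>0$ with the following property. For every $M\ge1$ there
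is a smooth $\dbar$-closed $(0,1)$-form $f_M$ on $\mathrm{Sym}_2$ such that
$\norm{f_M}_{L^\infty(\cD)}\le C$, and every solution of $\dbar u=f_M$ on $\cD$
satisfies $\norm{u}_{L^\infty(\cD)}\ge c\,2^M$.
\end{lemma}

\begin{proof}
Fix a nonzero function $\chi\in C_c^\infty(\{1/4<\abs{v}<1/2\})$ with
$0\le\chi\le1$, independently of $M$. Let $\ell_v$ be given by Proposition
\ref{measure}. By part (2) of that proposition, for each
$v_0\in\operatorname{supp}\chi$ there is $F\in\mathcal{P}$ such that
\begin{equation}
\label{good}
\norm{F}_v<1\qquad\text{and}\qquad\re\big(v^{-M}\ell_v(F)\big)>2^M
\end{equation}
at $v=v_0$. Both inequalities persist near $v_0$. Using a partition of unity, we
find finitely many $F_i\in\mathcal{P}$ and smooth $\chi_i\ge0$ such that
$\sum_i\chi_i=\chi$ and $F_i$ satisfies \eqref{good} on
$\operatorname{supp}\chi_i$.

Let $b_i\in C^\infty(\CC)$ solve $\partial b_i/\partial\overline v=\chi_i$, and
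define
\[
u_M=\sum_ib_i(\det Z)F_i(Z),\qquad
f_M=\dbar u_M=\sum_i\chi_i(\det Z)F_i(Z)\,\overline{d(\det Z)}.
\]
By Lemma \ref{fiber} and \eqref{good}, we have $\abs{F_i(Z)}<1$ whenever
$Z\in\overline{\cD}$ and $\chi_i(\det Z)\ne0$. So
$\abs{f_M}\le\abs{d(\det Z)}\le C$ on $\cD$.

Now consider the functional
\[
\Lambda(u)=\frac1{2\pi i}\int_{\abs{v}=1}v^{-M}\ell_v(u)\,dv,\qquad
u\in C(\overline{\cD}).
\]
Its norm is at most $2$, and it annihilates $\mathcal{P}$ by Proposition
\ref{measure}(1). The same property shows that $p_i(v)=v^{-M}\ell_v(F_i)$ is a
polynomial. Since $\det\Psi(s,v)=v$, Stokes' formula gives
\[
\Lambda(u_M)=\sum_i\frac1{2\pi i}\int_{\abs{v}=1}b_ip_i\,dv
=\frac1\pi\sum_i\int_{\mathbb{D}}\chi_ip_i\,dA,
\]
where $dA$ is area measure. By \eqref{good},
\begin{equation}
\label{large}
\re\Lambda(u_M)\ge\frac{2^M}\pi\int_{\mathbb{D}}\chi\,dA.
\end{equation}

Any solution of $\dbar u=f_M$ on $\cD$ has the form $u=u_M+h$ with $h$
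holomorphic on $\cD$. For $\rho<1$, the homogeneous expansion of $h(\rho Z)$
converges uniformly on $\overline{\cD}$, so $\Lambda(h(\rho\,\cdot))=0$.
Therefore
\[
\abs{\Lambda(u_M(\rho\,\cdot))}=\abs{\Lambda(u(\rho\,\cdot))}
\le2\norm{u}_{L^\infty(\cD)}.
\]
Let $\rho\to1$ and use \eqref{large}. The lemma follows with
$c=(2\pi)^{-1}\int\chi\,dA$.
\end{proof}

\subsection{Return to a General Symmetric Domain}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\iota$ and $\pi$ from Lemma \ref{retract}. The forms $\pi^*f_M$ are smooth
and $\dbar$-closed on $\CC^n$, and they are bounded on $\Omega$ uniformly in
$M$. If $\dbar u=\pi^*f_M$ on $\Omega$, then $u$ is smooth, and $u\circ\iota$
solves the equation with datum $f_M$ on $\cD$. By Lemma \ref{smooth},
$\norm{u}_{L^\infty(\Omega)}\ge c\,2^M$. After normalization, this proves (1).

Let $X$ be the Banach space of $(0,1)$-forms with coefficients in
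$C(\overline\Omega)$ that are $\dbar$-closed on $\Omega$ in the sense of
distributions. The space $Y=\{u\in L^\infty(\Omega):\dbar u\in X\}$ is complete
in the graph norm. If $\dbar:Y\to X$ were surjective, the open mapping theorem
would give a uniform bound for solutions, contrary to (1). This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{class}]
A bounded symmetric domain that is not a product of balls falls under Theorem
\ref{main}. For a product of balls $\Omega$, the theorem of Sergeev and Henkin
\cite{SH} gives a constant $C$ such that \eqref{dbar} has a solution with
$\norm{u}_\infty\le C\norm{f}_\infty$ whenever $f$ is $\dbar$-closed and smooth
on $\overline\Omega$. For general bounded data, dilate and mollify $f$, solve,
and take a weak* limit of the solutions.
\end{proof}

\subsection{Extension from the Quadrics}

\begin{proof}[Proof of Theorem \ref{ext}]
Let $X$ be the closure of $\mathcal{P}$ in $C(V_v\cap\overline{\cD})$. Its
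elements are holomorphic on $V_v\cap\cD$. Suppose that each of them has a
bounded holomorphic extension to $\cD$. The pairs
$(u,F)\in H^\infty(\cD)\times X$ with $u=F$ on $V_v\cap\cD$ form a Banach space,
which then projects onto $X$. By the open mapping theorem and Lemma \ref{fiber},
there is $C$ such that every $F\in\mathcal{P}$ has an extension $u$ from
$V_v\cap\cD$ with $\norm{u}_\infty\le C\norm{F}_v$.

Fix $M$, and let $\ell$ be as in Proposition \ref{measure}. For
$\abs{v}^{1/2}<\rho<1$, the function $u(\rho\,\cdot)$ is a uniform limit of
polynomials on $\overline{\cD}$. Hence $w\mapsto\ell_w(u(\rho\,\cdot))$ is
holomorphic on $\mathbb{D}$, is bounded by $2\norm{u}_\infty$, and vanishes to
order at least $M$ at $0$. For $w=v/\rho^2$, the points $\rho\Psi(s,w)$ lie in
$V_v\cap\cD$. So the Schwarz lemma gives
\[
\abs{\ell_w(F(\rho\,\cdot))}=\abs{\ell_w(u(\rho\,\cdot))}
\le2C\abs{w}^M\norm{F}_v.
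\]
Let $\rho\to1$ and take the supremum over $F$ with $\norm{F}_v\le1$. Proposition
\ref{measure}(2) yields $1\le C\abs{v}^M$, which is false for large $M$.
\end{proof}

\begin{remark}
The failure is not caused by the non-smooth part of $\partial\cD$. Given
$0<r<1$, repeat the proof of Lemma \ref{smooth} with $\chi$ supported in
$\{r/4<\abs{v}<r/2\}$, with $(2/r)^M$ in \eqref{good}, and with $\Lambda$
defined on the circle $\abs{v}=r$. Then $\norm{\Lambda}\le2r^{1-M}$, and every
solution has supremum at least $c_r2^M$ on $\cD\cap\{\abs{\det Z}<r\}$, where
$\partial\cD$ is real-analytic.

There the boundary is foliated by the discs $\Psi(s,\cdot)$, much as for the
product of a ball and a disc. The difference is the identity
$(\overline L+vL)\Psi=0$. It says that the CR structure induced on $S$ varies
with $v$, through the family found by Rossi \cite{Ros}. In a product the
structure is constant, and no measure can have both properties of Proposition
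\ref{measure}.
\end{remark}

\end{document}
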